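\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage{enumitem}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[subsection]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\mathfrak{p}}
\renewcommand{\thepart}{\Alph{part}}

\begin{document}
\title{Few Squares : Positive polynomials and Unimodular rows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a finitely generated $\R$-algebra of dimension at most $d$, where $d\geq 2$, whose set of real points is compact. We show that every strictly positive element of $A$ is a sum of $10\cdot 2^d$ squares in $A$. Thus the number of squares in Schm\"udgen's Positivstellensatz can be bounded in terms of the dimension alone. On a smooth surface with compact real locus, every nonnegative polynomial is a sum of $120$ squares. This gives real affine algebras of dimension two with finite Pythagoras number, a case left open by Choi, Dai, Lam and Reznick.

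The starting point is the passage between unimodular rows and elementary orbits on a quadric. Together with Suslin matrices, it shows that Pfister's bound $2^d$ can be attained with a denominator that has no real zeros. We then remove this denominator.
\end{abstract}

\maketitle

\section{Introduction}

Once a function is known to be a sum of squares, one wants to count them. For rational functions in $d$ real variables, A. Pfister \cite{Pf} showed that $2^d$ squares are always enough, whatever the degree. For polynomials no such bound exists: already in $\R[x,y]$ there are sums of squares that need arbitrarily many terms \cite{CDLR}. In this paper we will see that a bound of Pfister's type returns on a \emph{compact} variety, with no denominators at all.

Let $A$ be a finitely generated $\R$-algebra and $X(\R)$ its set of real points. Here are two counting problems for $A$.

\subsection{First count : Positive polynomials}
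Suppose that $X(\R)$ is compact. A theorem of K. Schm\"udgen \cite{Sm} says that every $f\in A$ which is strictly positive on $X(\R)$ is a sum of squares in $A$. Does the number of squares have to grow with $f$?

The Gram matrix method \cite{CLR} bounds this number in terms of the degrees of the summands, and these degrees are unbounded. To our knowledge, no bound independent of $f$ was available even on the $2$-sphere. The main result of the paper (Theorem \ref{main}) is that, for $d\geq 2$ and $\dim A\leq d$,
\[ f>0 \text{ on } X(\R) \quad\Longrightarrow\quad f \text{ is a sum of } 10\cdot 2^d \text{ squares in } A. \]
The algebra may be singular or nonreduced.

\subsection{Second count : The Pythagoras number of a surface}
The Pythagoras number $p(A)$ is the least $N$ (possibly $\infty$) such that every sum of squares in $A$ is a sum of $N$ squares. Choi, Dai, Lam and Reznick \cite{CDLR} proved that $p(A)$ is finite for affine curves, infinite for $\R[x,y]$, and infinite whenever $X(\R)$ has dimension at least three. They left open whether it is infinite for every real surface.

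It is not. We prove (Theorem \ref{surface}) that $p(A)\leq 120$ for every smooth surface with compact real locus. For example,
\[ 4\;\leq\; p\bigl(\R[x,y,z]/(x^2+y^2+z^2-1)\bigr)\;\leq\; 120, \]
where the lower bound comes from the function field \cite{CEP}.

\subsection{Where unimodular rows come in}
V. Chintala \cite{C} identifies the elementary orbit of a point $(v,w)$ on the quadric $v\cdot w^\intercal=1$ with the elementary orbit of the unimodular row $v$, and uses Suslin matrices to compose such points. We apply both halves of this idea to the quadric
\[ x_1^2+\cdots+x_{2^d}^2=f\,(y_0^2+\cdots+y_d^2). \]
Moving points along elementary orbits, we glue local solutions into a unimodular one. This needs $d+1$ variables on the right. The Suslin matrix of a row of length $d+1$ has size exactly $2^d$, and so it composes the two sides. The result (Theorem \ref{regular}) is that $b^2f$ is a sum of $2^d$ squares, for some $b$ whose real zeros are among those of $f$.

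\begin{rmk}
The closest earlier result on denominators is due to L. Mah\'e \cite{M}. His general bounds, for positive regular functions and for $-1$ in algebras without real points, are of the order $2^{d+1}+d$. Theorem \ref{regular} brings the first of these down to $2^d$. His bounds could replace Parts A and B in our main proof, at the price of a larger constant.

The splitting theorem of Part A is a version of M. Ojanguren's \cite{O}, with a hypothesis on residue fields in place of local rings. Its induction follows B. Plumstead \cite{Pl}, and the transitivity lemma behind it is classical \cite{Ro,B2}.

In Part C, the first step of the main proof is a counted form of T. W\"ormann's argument \cite{BW}. The tangent space computation in Lemma \ref{open} is in the spirit of Fr\"oberg, Ottaviani and Shapiro \cite{FOS}, who treat generic complex forms. That nonnegative polynomials on smooth compact surfaces are sums of squares, with no bound on their number, is a theorem of C. Scheiderer \cite{Sc}. Our proof of the bound uses reflexive lattices as in \cite{CS,CDLR}, and a positive partition of unity as in \cite{KMS}.
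\end{rmk}

\subsection{Overview}
There are three parts. Part A produces unimodular isotropic vectors over Noetherian rings. Part B uses them to find denominators without real zeros. Part C removes the denominators, and it is the only place where compactness is used. A reader interested mainly in positive polynomials can take Lemmas \ref{multiply} and \ref{common} on trust and start there.

\subsection{Notation}
All rings are commutative and contain $\frac12$. A \emph{quadratic space} $(V,q)$ over $R$ is a finitely generated projective module whose bilinear form $\langle v,w\rangle=q(v+w)-q(v)-q(w)$ is nonsingular. A vector $v$ is \emph{unimodular} if $\langle v,V\rangle=R$, and \emph{isotropic} if $q(v)=0$. We write $H(R^n)$ for the hyperbolic space, $[N]$ for the form $|x|^2=x_1^2+\cdots+x_N^2$, and $k(\p)$ for the residue field at a prime $\p$. The set of sums of $N$ squares in a ring is denoted by $\Sigma_N$.

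\part{Elementary orbits and a splitting theorem}

\section{Preliminaries : From rows to quadrics}

We need two standard facts about a Noetherian ring $R$ (see \cite{B1}).
\begin{enumerate}[label={\alph*.}]
\item Let $r>\dim R$ and $a_1,\dots,a_r,b\in R$. Then there are $t_i\in R$ such that $b$ lies in the radical of $(a_1+t_1b,\dots,a_r+t_rb)$. In particular, if $(a_1,\dots,a_r,b)$ is unimodular, so is this shorter row.
\item If $n\geq\dim R+2$, the elementary group $E_n(R)$ acts transitively on unimodular rows of length $n$.
\end{enumerate}
For (a), choose the $t_i$ one at a time, so that $a_i+t_ib$ avoids those minimal primes over the earlier entries which do not contain $b$. A prime containing all $r$ entries but not $b$ would then have height at least $r$.

\subsection{The elementary group}
Let $V=H(R^n)\perp V'$, with hyperbolic basis $e_i,f_i$. We write a vector as
\[ v=(x,y,m)=\sum x_ie_i+\sum y_if_i+m, \qquad q(v)=x\cdot y^\intercal+q(m). \]
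For $e\in\{e_i,f_i\}$ and $u$ orthogonal to both $e_i$ and $f_i$, the Eichler transformation
\[ T(e,u)\,v=v+\langle v,e\rangle u-\langle v,u\rangle e-q(u)\langle v,e\rangle e \]
is an isometry, with inverse $T(e,-u)$. Let $E(V)$ be the group generated by these transformations.

For $j\neq i$, the map $T(e_i,\lambda f_j)$ subtracts $\lambda x_j$ from $x_i$ and adds $\lambda y_i$ to $y_j$. Hence $E(V)$ contains
\begin{equation}\label{rows}
(x,y,m)\longmapsto \bigl(x\varepsilon,\;y(\varepsilon^{\intercal})^{-1},\;m\bigr)\qquad\text{for all }\varepsilon\in E_n(R).
\end{equation}
As in \cite{C}, this lets us move a vector by moving its row $x$.

\begin{lemma}\label{transitive}
Let $R$ be Noetherian and $n\geq\dim R+2$. Then every unimodular $v\in V$ lies in the $E(V)$-orbit of $e_1+q(v)f_1$.
\end{lemma}

\begin{proof}
We first make the row $x$ unimodular. Let $I=(x_1,\dots,x_n)$.

For $u\in V'$, the map $T(f_i,u)$ fixes $x$. Modulo $I$, it fixes $m$ and subtracts $\langle m,u\rangle$ from $y_i$. So by (a) we can make $y$ unimodular modulo $I$. By (b) and \eqref{rows} we can then arrange that $y\equiv(1,0,\dots,0)$ modulo $I$. These moves do not change $I$.

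By (a) and \eqref{rows}, we can add multiples of $x_1$ to $x_2,\dots,x_n$ so that $(x_2,\dots,x_n)$ has the same radical as $I$. This changes $y_1$ by an element of $(y_2,\dots,y_n)\subseteq I$. Hence the row $(x_2,\dots,x_n,y_1)$ is now unimodular. Using (a) again, choose $\lambda_j$ such that $(x_j+\lambda_jy_1)_{j\geq2}$ is unimodular. After applying $T(e_1,\sum_{j\geq 2}\lambda_je_j)$, the row $x$ is unimodular.

By (b) and \eqref{rows}, we may now assume that $v=e_1+y_1f_1+u$ with $u$ orthogonal to $e_1$ and $f_1$. Then $T(f_1,-u)v=e_1+q(v)f_1$.
\end{proof}

\section{The splitting theorem}

\begin{thm}\label{split}
Let $R$ be a Noetherian ring of dimension at most $d$, and $V$ a quadratic space over $R$. Suppose that $V\otimes k(\p)$ has Witt index at least $d+1$ for every prime $\p$. Then $V$ contains a unimodular isotropic vector.
\end{thm}

\begin{proof}
Unimodular isotropic vectors lift from $R/I$ to $R$ whenever $R$ is $I$-adically complete. Indeed, take a lift $v$ and a vector $w$ with $\langle v,w\rangle=1$, and solve $q(v+\lambda w)=0$ with $\lambda\in I$ by Hensel's lemma. In particular, we may assume that $R$ is reduced.

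The total ring of fractions of $R$ is then the product of the residue fields at the minimal primes. So there is a nonzerodivisor $s$ such that
\[ V_s=H(R_s^{d+1})\perp V'. \]
If $s$ is a unit we are done, and this covers the case $d=0$.

Otherwise $\dim R/s\leq d-1$, and by induction $V/sV$ has a unimodular isotropic vector. Lift it to such a vector $v$ of $\widehat V=V\otimes\widehat R$, where $\widehat R$ is the $s$-adic completion. We have $\dim\widehat R\leq d$, and $s$ lies in every maximal ideal of $\widehat R$. Hence $\dim\widehat R_s\leq d-1$. By Lemma \ref{transitive}, the vector $v$ is obtained from $e_1$ by a product of Eichler transformations over $\widehat R_s$.

Express the parameters $u$ of these transformations in terms of generators of the corresponding $R_s$-modules $\{e_i,f_i\}^\perp$. This gives $v=\Psi(c_1,\dots,c_r)$, where $c_j\in\widehat R_s$ and $\Psi$ is a polynomial with coefficients in $V_s$. For all $a_j\in R_s$, the vector $\Psi(a_1,\dots,a_r)$ lies in the $E(V_s)$-orbit of $e_1$, so it is unimodular and isotropic over $R_s$.

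Since $\widehat R_s=R_s+s^k\widehat R$ for all $k$, we can choose the $a_j$ so close to the $c_j$ that $v'=\Psi(a_1,\dots,a_r)$ satisfies $v'-v\in s\widehat V$. Then $v'\in V_s\cap\widehat V=V$. This vector is isotropic. It is unimodular after inverting $s$ and also modulo $s$, so it is unimodular.
\end{proof}

\part{Denominators without real zeros}

\section{Preliminaries : Suslin matrices and Pfister's theorems}

From now on $A$ is a finitely generated $\R$-algebra of dimension at most $d$, where $d\geq1$. We measure lengths in units of $2^d$, and put
\[ \Omega_k=\Sigma_{k\cdot2^d}. \]
Clearly $\Omega_j+\Omega_k\subseteq\Omega_{j+k}$.

\subsection{Suslin matrices}
For rows $v=(a,v')$ and $w=(b,w')$ of length $d+1$, define recursively
\[ \mathcal S_0(a,b)=(a),\qquad
\mathcal S_d(v,w)=\begin{pmatrix} aI&\mathcal S_{d-1}(v',w')\\ -\mathcal S_{d-1}(w',v')^\intercal& bI\end{pmatrix}. \]
This matrix has size $2^d$, and $\mathcal S_d(w,v)^\intercal\,\mathcal S_d(v,w)=(v\cdot w^\intercal)I$ (see \cite{Su,C}). Taking $v=w=y$ gives the Hurwitz--Radon type identity
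\begin{equation}\label{compose}
|\mathcal S_d(y,y)\,x|^2=|y|^2\,|x|^2\qquad(y\in A^{d+1},\ x\in A^{2^d}).
\end{equation}
Applying it to $k$ blocks of length $2^d$, we get the following.

\begin{lemma}\label{multiply}
The set $\Omega_k$ is stable under multiplication by $\Sigma_{d+1}$. In particular, it is stable under multiplication by $P(t)$, for any $t\in A$ and any polynomial $P\in\R[T]$ which is nonnegative on $\R$.
\end{lemma}

The second statement holds because such a $P$ is a sum of two squares in $\R[T]$.

\subsection{Facts about fields}\label{fields}
We use the following classical results (see \cite{BCR,L,Pf}).
\begin{enumerate}[label={\alph*.}]
\item (Artin--Lang) If $f\in A$ is nonnegative on $X(\R)$, then $f$ is a sum of squares in every residue field $k(\p)$. This includes the case $X(\R)=\emptyset$.
\item (Pfister) In a field of transcendence degree at most $d$ over $\R$, every sum of squares is a sum of $2^d$ squares.
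\item (Pfister) If $a$ is a nonzero sum of $2^d$ squares in a field, then $a[2^d]\cong[2^d]$. In particular, if $-1$ is a sum of $2^d$ squares, then $[2^{d+1}]$ is hyperbolic.
\end{enumerate}

\section{Pfister's bound for regular functions}

\begin{thm}\label{regular}
Let $f\in A$ be nonnegative on $X(\R)$. Then there is $b\in A$, vanishing at a real point only if $f$ does, such that $b^2f$ is a sum of $2^d$ squares in $A$.
\end{thm}

\begin{proof}
Over $A[1/f]$, consider the quadratic space $V=[2^d]\perp(-f)[d+1]$. By \S\ref{fields}, we have $[2^d]\cong f[2^d]$ over each residue field. As $d+1\leq2^d$, the space $V\otimes k(\p)$ contains $f[d+1]\perp(-f)[d+1]$, and so has Witt index at least $d+1$.

Theorem \ref{split} gives a unimodular vector $(x,y)$ with $|x|^2=f|y|^2$. At a real point where $f\neq0$ we have $y\neq0$, since otherwise $x$ would vanish too. After multiplying $x$ and $y$ by a power of $f$, we may assume that their entries lie in $A$ and that the equation holds in $A$. Put $b=|y|^2$. By \eqref{compose},
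\[ b^2f=|y|^2|x|^2=|\mathcal S_d(y,y)\,x|^2.\qedhere \]
\end{proof}

\begin{lemma}\label{level}
If $X(\R)$ is empty, then $-1$ is a sum of $2^d+d+1$ squares in $A$.
\end{lemma}

\begin{proof}
By \S\ref{fields}, the form $[2^{d+1}]$ is hyperbolic over each residue field. So its subform $[2^d+d+1]$ has Witt index at least $d+1$ there. By Theorem \ref{split}, this subform has a unimodular isotropic vector $v$ over $A$. If $\langle v,w\rangle=1$, then $q\bigl(w-(1+q(w))v\bigr)=-1$.
\end{proof}

In Part C, we need a denominator whose lower bound is itself certified by few squares.

\begin{lemma}\label{common}
Let $d\geq2$, and let $f_1,\dots,f_r\in A$ be strictly positive on $X(\R)$. Then there is a square $B\in A$ such that $B-1\in\Omega_2$ and $Bf_i\in\Omega_1$ for all $i$.
\end{lemma}

\begin{proof}
Let $b$ be the product of the denominators given by Theorem \ref{regular}. Then $A/(b)$ has no real points. By Lemma \ref{level}, there is $\sigma\in\Sigma_{2^d+d+1}$ with $1+\sigma\in(b)$. Take $B=(1+\sigma)^2$. It is $b^2$ times a square, so $Bf_i\in\Omega_1$. Finally, $B-1=2\sigma+\sigma^2$ is a sum of $2^d+d+2\leq2^{d+1}$ squares.
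\end{proof}

\part{Removing the denominators}

\section{One polynomial dominates all the others}

By Noether normalization, there are $x_1,\dots,x_d\in A$ such that $A$ is integral over the subalgebra that they generate. Fix these elements and put
\[ \rho=\prod_{j=1}^d(1+x_j^2). \]
Then $\rho\in\Sigma_2$. Moreover,
\begin{equation}\label{rho}
\rho-1=\sum_{j=1}^d x_j^2\prod_{i<j}(1+x_i^2)\;\in\;\Sigma_{2d}\subseteq\Omega_1 .
\end{equation}
We will bound any square in $A$ by a multiple of a power of $\rho$, using boundedly many squares. The required squares come from the torus.

Let $\mathcal T=\R[\cos\theta_j,\sin\theta_j: 1\leq j\leq d]$ be the ring of real trigonometric polynomials, and let $\tau$ be a new variable. With $z_j=\cos\theta_j+i\sin\theta_j$, the complexification of $\mathcal T[\tau]$ is $\mathbb C[z_1^{\pm1},\dots,z_d^{\pm1},\tau]$. Its conjugation sends $z_j$ to $z_j^{-1}$ and fixes $\tau$.

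For $k,m\geq1$, let $W_{k,m}\subset\mathcal T[\tau]$ consist of the elements that have degree at most $2m$ in $\tau$ and involve only monomials $z^\alpha$ with $\alpha\in[-k,k]^d$. It is a finite dimensional real vector space.

\begin{lemma}\label{open}
Every element of $W_{k,m}$ sufficiently close to $1+\tau^{2m}$ is a sum of $2^{d+1}$ squares in $\mathcal T[\tau]$.
\end{lemma}

\begin{proof}
Let $P$ be the space of complex polynomials of degree at most $k$ in each $z_j$ and at most $m$ in $\tau$. Letting $\nu$ run over $\{0,k\}^d$, consider
\[ \Phi:P^{2^d}\longrightarrow W_{k,m},\qquad (h_\nu)\longmapsto2^{-d}\sum_\nu h_\nu\overline{h_\nu}. \]
Each $h_\nu\overline{h_\nu}$ is a sum of two squares in $\mathcal T[\tau]$. The point $h_\nu=z^\nu(1+i\tau^m)$ maps to $1+\tau^{2m}$. By the implicit function theorem, it is enough to show that the differential of $\Phi$ is onto at this point.

The image of the differential is $\operatorname{Re}U$, where
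\[ U=(1-i\tau^m)\,U_0,\qquad U_0=\sum_\nu z^{-\nu}P. \]
The boxes $[0,k]^d-\nu$ cover $[-k,k]^d$. So $U_0$ is spanned by all $z^\alpha\tau^j$ with $\alpha\in[-k,k]^d$ and $0\leq j\leq m$, and it is stable under conjugation. Therefore
\[ U+\overline U=U_0+\tau^mU_0=W_{k,m}\otimes\mathbb C . \]
If $\omega\in W_{k,m}$ is written as $u+\overline{u'}$ with $u,u'\in U$, then $\omega=\operatorname{Re}(u+u')$. Hence $\operatorname{Re}U=W_{k,m}$.
\end{proof}

\begin{lemma}\label{dominate}
Let $B\in A$ be a square. Then $\rho^K-cB\in\Omega_3$ for some odd integer $K>0$ and some real number $0<c<1$.
\end{lemma}

\begin{proof}
There is a homomorphism $\mathcal T\to A[1/\rho]$ given by
\[ \cos\theta_j\mapsto\frac{1-x_j^2}{1+x_j^2},\qquad\sin\theta_j\mapsto\frac{2x_j}{1+x_j^2}. \]
Its image contains $x_j^l/(1+x_j^2)$ for $l=0,1,2$. So it contains $a/\rho^n$ whenever $a$ is a polynomial of degree at most $2n$ in each $x_j$.

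Take an equation $B^m+a_1B^{m-1}+\cdots+a_m=0$, where the $a_l$ are polynomials in $x_1,\dots,x_d$. Choose an even integer $e>0$ so large that each $a_l/\rho^{el}$ is the image of some $\alpha_l\in\mathcal T$. For real $\lambda$, put
\[ F_\lambda=\tau^m+\lambda\alpha_1\tau^{m-1}+\cdots+\lambda^m\alpha_m\in\mathcal T[\tau]. \]
For a suitable $k$, independent of $\lambda$, the element $1+F_\lambda^2-\lambda\tau$ lies in $W_{k,m}$. It tends to $1+\tau^{2m}$ as $\lambda\to0$. By Lemma \ref{open}, we can fix $0<\lambda<1$ for which it is a sum of $2^{d+1}$ squares.

Now send $\tau$ to $\lambda B/\rho^e$. Then $F_\lambda$ goes to $0$. So with $c=\lambda^2$, the element $1-cB/\rho^e$ is a sum of $2^{d+1}$ squares in $A[1/\rho]$. Clear denominators with a large even power of $\rho$, and multiply once more by $\rho\in\Sigma_2$. By Lemma \ref{multiply}, we get an odd $K>e$ such that
\[ \rho^K-c\rho^{K-e}B\in\Omega_2 . \]
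Since $K-e$ is odd, the polynomial $(T^{K-e}-1)/(T-1)$ is positive on $\R$. So \eqref{rho} and Lemma \ref{multiply} give $c(\rho^{K-e}-1)B\in\Omega_1$. Adding the two elements proves the lemma.
\end{proof}

\section{Positive polynomials on compact varieties}

We recall the Markov--Luk\'acs theorem \cite[Theorem 1.21.1]{Sz}. A polynomial $P\in\R[T]$ which is nonnegative on an interval $[0,\beta]$ has one of the forms $Ta^2+(\beta-T)b^2$ or $a^2+T(\beta-T)b^2$. In the second case,
\[ \beta P=T\bigl(a^2+(\beta-T)^2b^2\bigr)+(\beta-T)\bigl(a^2+T^2b^2\bigr). \]
So in both cases
\begin{equation}\label{lukacs}
P=TP_1+(\beta-T)P_2,\qquad P_1,P_2\text{ sums of two squares in }\R[T].
\end{equation}

\begin{thm}\label{main}
Let $d\geq2$, and let $A$ be a finitely generated $\R$-algebra of dimension at most $d$ such that $X(\R)$ is compact. Then every $f\in A$ which is strictly positive on $X(\R)$ is a sum of $10\cdot2^d$ squares in $A$.
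\end{thm}

\begin{proof}
By compactness, there are real numbers $\delta>0$, $c_0>1$ and $c_1>0$ such that
\[ h=f-\delta,\qquad c_0-\rho,\qquad c_1-h^2 \]
are strictly positive on $X(\R)$. Lemma \ref{common} gives a square $B$ with
\begin{equation}\label{data}
Bh,\quad B(c_0-\rho),\quad B(c_1-h^2)\ \in\ \Omega_1,\qquad B-1\in\Omega_2 .
\end{equation}

\vskip 2mm
\noindent\emph{Step 1 : An upper bound for $B$.}
Take $K$ and $c$ as in Lemma \ref{dominate}. Since $B$ is a square, $B(\rho^K-cB)\in\Omega_3$. Since $K$ is odd, the polynomial $(c_0^K-T^K)/(c_0-T)$ is positive on $\R$. So $B(c_0^K-\rho^K)\in\Omega_1$, by \eqref{data} and Lemma \ref{multiply}.

Put $\mu=c_0^K/c>1$. Adding these two elements and dividing by $c$ gives $B(\mu-B)\in\Omega_4$. Hence
\[ \mu(\mu-B)=(\mu-B)^2+B(\mu-B)\in\Omega_5 . \]
Now put $t=1-B/\mu$ and $\beta=1-1/\mu$, so that $0<\beta<1$. We have
\begin{equation}\label{interval}
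t\in\Omega_5,\qquad\beta-t=(B-1)/\mu\in\Omega_2 .
\end{equation}

\vskip 2mm
\noindent\emph{Step 2 : A truncated geometric series.}
For $j\geq1$, we have
\[ h(1-t^{2j+1})=\mu^{-1}Bh\,(1+t+\cdots+t^{2j})\in\Omega_1, \]
because $1+T+\cdots+T^{2j}$ is positive on $\R$. What remains of $f$ is
\[ \delta+ht^{2j+1}=\tfrac12t^{2j}(h+t)^2+\tfrac12t^{2j}(c_1\mu-h^2)+P(t), \]
where
\[ P(T)=\delta-\tfrac12T^{2j}(c_1\mu+T^2). \]
As $\beta<1$, we can fix $j$ so large that $P$ is positive on $[0,\beta]$. Write $P$ as in \eqref{lukacs}.

\vskip 2mm
\noindent\emph{Step 3 : The count.}
Substituting $\mu t=\mu-B$ and $\mu(\beta-t)=B-1$, one checks that
\[ c_1\mu-h^2=B(c_1-h^2)+c_1\mu\,t+\mu h^2(\beta-t). \]
Collecting terms, we obtain
\begin{equation*}
\begin{split}
f={}&h(1-t^{2j+1})+\tfrac12t^{2j}(h+t)^2+\tfrac12t^{2j}B(c_1-h^2)\\
&+t\,\bigl(P_1(t)+\tfrac12c_1\mu\,t^{2j}\bigr)+(\beta-t)\bigl(P_2(t)+\tfrac12\mu h^2t^{2j}\bigr).
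\end{split}
\end{equation*}
Each of the first three terms lies in $\Omega_1$. In the last two terms, the factors in large brackets are sums of three squares, and $3\leq d+1$. By \eqref{interval} and Lemma \ref{multiply}, these terms lie in $\Omega_5$ and $\Omega_2$ respectively. Hence $f\in\Omega_{10}$.
\end{proof}

The same bound holds for sets defined by inequalities.

\begin{cor}
Let $d\geq2$ and $g_1,\dots,g_r\in\R[x_1,\dots,x_d]$. Suppose that $K=\{g_1\geq0,\dots,g_r\geq0\}$ is compact. Then every polynomial $f$ which is strictly positive on $K$ can be written as
\[ f=\sum_{\epsilon\in\{0,1\}^r}\sigma_\epsilon\,g_1^{\epsilon_1}\cdots g_r^{\epsilon_r}, \]
where each $\sigma_\epsilon$ is a sum of $10\cdot2^d$ squares of polynomials.
\end{cor}

\begin{proof}
The algebra $A=\R[x,u_1,\dots,u_r]/(u_i^2-g_i)$ has dimension $d$ and compact real locus. It is free over $\R[x]$, with basis the monomials $u^\epsilon$. Apply Theorem \ref{main} and compare the coefficients of $1$, noting that this coefficient in $(\sum h_\epsilon u^\epsilon)^2$ is $\sum h_\epsilon^2g^\epsilon$.
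\end{proof}

\section{The Pythagoras number of a compact surface}

In dimension at most two we can allow $f$ to have zeros. The following lemma absorbs them into a quadratic space.

\begin{lemma}\label{lattice}
Let $A$ be a smooth domain over $\R$ of dimension at most two, and let $f\neq0$ be nonnegative on $X(\R)$. Then there is a submodule $J\subseteq A^4$ of rank $4$ on which $q(\eta)=|\eta|^2/f$ defines a quadratic space over $A$.
\end{lemma}

\begin{proof}
Let $\p$ be a prime of height one, with uniformizer $\pi$. If $f$ has even valuation $2k$ at $\p$, put $J_\p=\pi^kA_\p^4$.

Suppose that the valuation is $2k+1$. By \S\ref{fields}, $f$ is a sum of squares in the fraction field of $A$. If $k(\p)$ were formally real, such a sum would have even valuation. So $-1$ is a sum of squares in $k(\p)$. This field has transcendence degree at most one, so $[4]$ is hyperbolic over it, again by \S\ref{fields}. Let $L\subset A_\p^4$ be the preimage of a totally isotropic plane in $k(\p)^4$. The form $|\eta|^2$ is divisible by $\pi$ on $L$. Since $L$ has colength two, its Gram determinant is $\pi^4$ times a unit. Hence $|\eta|^2/\pi$ is nonsingular on $L$, and we put $J_\p=\pi^kL$.

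In both cases $q$ is integral and nonsingular on $J_\p$. Also $J_\p=A_\p^4$ for all but finitely many $\p$. So $J=\bigcap_\p J_\p$ is a reflexive submodule of $A^4$ with these localizations. It is projective, because $A$ is regular of dimension at most two. The form $q$ is integral and nonsingular in codimension one, and therefore everywhere, as $A$ is normal.
\end{proof}

\begin{thm}\label{surface}
Let $A$ be a smooth $\R$-algebra of dimension at most two such that $X(\R)$ is compact. Then every $f\in A$ which is nonnegative on $X(\R)$ is a sum of $120$ squares in $A$. In particular, $p(A)\leq120$.
\end{thm}

\begin{proof}
Since $A$ is a finite product of domains, we may assume that it is a domain and that $f\neq0$. Take $(J,q)$ from Lemma \ref{lattice}. The set where $f\neq0$ is dense in $X(\R)$, by smoothness. So each $q(\eta)$ is nonnegative on $X(\R)$.

Given finitely many primes of $A$, some value $q(\eta)$ lies in none of them. To see this, enlarge the primes to maximal ideals and use the Chinese remainder theorem. Apply this three times, each time to the minimal primes over the values already chosen. As $\dim A\leq2$, we get $\eta_1,\eta_2,\eta_3\in J$ such that the elements $q_i=q(\eta_i)$ generate the unit ideal, say $\sum a_iq_i=1$.

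The sum $Q=q_1+q_2+q_3$ is strictly positive on $X(\R)$. By the Weierstrass approximation theorem, we can choose $g\in A$ so close to $1/Q$ on $X(\R)$ that the three elements
\[ b_i=g+(1-gQ)a_i \]
are strictly positive there. They satisfy $\sum b_iq_i=gQ+(1-gQ)=1$. Therefore
\[ f=b_1|\eta_1|^2+b_2|\eta_2|^2+b_3|\eta_3|^2 . \]
By Theorem \ref{main} with $d=2$, each $b_i$ is a sum of $40$ squares. Applying Euler's four square identity to ten blocks of four, so is $b_i|\eta_i|^2$.
\end{proof}

We end with counted versions of two familiar results: the theorems of Reznick \cite{Re} and Scheiderer \cite{Sc} on uniform denominators, and the Fej\'er--Riesz theorem in several variables \cite{D,Sc}.

\begin{cor}
Let $d\geq2$.
\begin{enumerate}[label={\alph*.}]
\item If $F$ is a positive definite form in $x_0,\dots,x_d$, then $|x|^{2N}F$ is a sum of $10\cdot2^d$ squares of forms, for some $N$. If $F$ is a nonnegative ternary form, the same holds with $120$ squares.
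\item A strictly positive trigonometric polynomial in $d$ variables is a sum of $5\cdot2^d$ terms $|h(z)|^2$ with $h\in\mathbb C[z_1,\dots,z_d]$. For a nonnegative one in two variables, $60$ terms suffice.
\end{enumerate}
\end{cor}

\begin{proof}
For (a), the complement of the quadric $|x|^2=0$ in $\mathbb P^d_\R$ is smooth and affine, with real locus $\mathbb P^d(\R)$. Apply Theorems \ref{main} and \ref{surface} to $F/|x|^{\deg F}$ and clear denominators.

For (b), apply the same theorems to $\mathcal T$. Pair the squares as $h_1^2+h_2^2=|h_1+ih_2|^2$, and multiply each $h_1+ih_2$ by a monomial to make it a polynomial in $z$.
\end{proof}

\subsection{A question about the constant}
Our proofs give no useful control on the degrees of the squares, and we do not expect the constants $10$ and $120$ to be optimal. Theorem \ref{regular} loses nothing against Pfister's bound, so the whole factor $10$ is the cost of removing the denominator. Is every strictly positive polynomial on a compact variety of dimension $d$ a sum of $2^d+1$ squares? And what is the exact Pythagoras number of the $2$-sphere?

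\end{document}
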